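\documentclass[aps,amssymb]{revtex4}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\allowdisplaybreaks

\begin{document}
\title{The exact law of the number of crossing clusters in a rectangle with free sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the law of the number $N$ of loops of a conformal loop ensemble (CLE$_\kappa$, $4<\kappa<8$) that touch two opposite sides of a conformal rectangle. For $\kappa=6$, this is the continuum limit of the number of spanning clusters in critical percolation, for which exact formulas were known for $\PP\{N\geq1\}$ (Cardy's formula) and for the mean. For other $\kappa$, it corresponds to the critical random cluster model with all four sides free, where to our knowledge even $\PP\{N\geq1\}$ was unknown.

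We prove that each probability $\PP\{N\geq k\}$ is a single contour integral of a Virasoro conformal block against an explicit product of double gamma functions, and that the generating function of $N$ is a convergent sum of infinitely many non-degenerate blocks. We also prove that $N$ is distributed as a sum of independent Bernoulli variables. The proofs rest on the analysis of a single null-state partial differential equation, whose solution space is infinite-dimensional. They use no assumption from conformal field theory.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Take critical percolation on a fine lattice in a rectangle of width one and height $t$, with no condition imposed on any side, and let $N$ be the number of distinct open clusters that join the left side to the right side. In the continuum limit, the chance that there is no such cluster is given by Cardy's formula \cite{cardy92},
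\be\label{cardy}
\PP\{N=0\}=\frac{3\Gamma(2/3)}{\Gamma(1/3)^2}\,x^{1/3}\,{}_2F_1\Big(\frac13,\frac23;\frac43;x\Big),\qquad t=\frac{K(1-x)}{K(x)},
\ee
where $K$ is the complete elliptic integral of the first kind. Smirnov proved this for the triangular lattice \cite{smirnov}. Exact formulas are also known for the mean of $N$ \cite{cardy01,hs} and for the probability of simultaneous horizontal and vertical crossings \cite{watts,dubedat}.

Much less is known about the law of $N$. Aizenman \cite{aizenman} showed that several spanning clusters coexist with positive probability and that $-\log\PP\{N\geq k\}$ is of order $k^2$. Cardy \cite{cardy98} predicted the exponents that govern long rectangles. For a rectangle of fixed shape, the probabilities with $k\geq2$ have been taken from simulations, which give $\PP\{N\geq2\}\approx0.00658(3)$ for the square \cite{sk}.

The same question arises for the critical random cluster model with cluster weight $Q\in(0,4)$, and here the boundary condition matters. If the sides of a polygon are alternately free and wired, then every vertex carries a degenerate operator of conformal field theory (CFT) and contributes a null-state partial differential equation (PDE). Flores and Kleban \cite{fk} proved that the M\"obius covariant solutions of this system with at most power-law growth form a space of Catalan dimension, and Chen, Huang, and Wu \cite{chw} have removed the growth condition. The known crossing formulas for such polygons are built from this finite-dimensional space \cite{fskz,mw,fpw}. Connectivities of four points on a free boundary also solve a differential equation of finite order \cite{cai}. But if all sides are free and we ask for connections between arcs, then the boundary condition does not change at the vertices, and this system is not available. We know of no earlier formula, proven or conjectured, for the crossing probability of a free rectangle when $Q\neq1$.

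In this article, we solve both problems in the continuum. The cluster boundaries of the free model correspond to the loops of CLE$_\kappa$ \cite{sheffield}, with $\sqrt Q=-2\cos(4\pi/\kappa)$ and $\kappa\in(4,8)$. From now on, \emph{$N$ is the number of CLE$_\kappa$ loops that touch both the left and the right side of the rectangle.} Convergence of the lattice loops is known for site percolation on the triangular lattice \cite{smirnov,cn} and for $Q=2$ \cite{ks}, and conformal invariance for $1\leq Q\leq4$ is the subject of the recent preprint \cite{openai}. Our theorems concern CLE$_\kappa$ itself and do not use these results.

\subsection{Results and organization}\label{results}

We map the rectangle onto the upper half-plane so that its left side goes to $(-\infty,0)$ and its right side to $(x,1)$, with $x$ as in (\ref{cardy}). We set
\be\label{params}
g:=\frac4\kappa\in\Big(\frac12,1\Big),\qquad p_0:=\frac{1-g}2,\qquad h(p):=\frac{p^2-p_0^2}{g},\qquad Z(p):=\frac{\cos2\pi p+\cos3\pi g}{\cos3\pi g-\cos\pi g}.
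\ee

Two special functions enter the answer. The first is the Virasoro conformal block \cite{bpz} with central charge $c_\kappa=(6-\kappa)(3\kappa-8)/2\kappa$, four external weights zero, and internal weight $h=h(p)$. If $p$ is not real, then $h$ is not in the Kac table, and the Verma module of weight $h$ has a non-degenerate Shapovalov form. Let $v_0$ be its normalized highest-weight vector, and let $v_n$ be the vector of level $n$ with $L_kv_n=(h+n-k)v_{n-k}$ for $1\leq k\leq n$. The block is
\be\label{block}
\mathcal F_h(x):=\sum_{n\geq0}\langle v_n,v_n\rangle\,x^{h+n}=x^h\Big(1+\frac h2x+\dotsm\Big).
\ee
The second is $G(y):=(2\pi)^{y/2g}/\Gamma_2(y\,|\,1,g)$, where $\Gamma_2$ is the double gamma function \cite{barnes}. The function $G$ is entire, is positive on $(0,\infty)$, vanishes exactly at the points $-k-lg$ with integers $k,l\geq0$, and satisfies
\be\label{Gshift}
G(y+g)=\Gamma(y)G(y),\qquad \log G(y)=O(|y|^3)\quad\text{as $y\to\infty$ with $\re y>0$}.
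\ee
Writing $s=p-p_0$, we define
\be\label{Ddef}
\Omega(p):=\frac{G(s+1)\,G(s+2)\,G(s+g)\,G(s+g+1)}{G(2s+2)},\qquad D(p):=\frac{\Omega(p)\,\Omega(-p)}{\Omega(p_0)\,\Omega(-p_0)},
\ee
\be\label{Adef}
B(p):=\frac{\cos2\pi p-\cos2\pi p_0}{\pi\sin2\pi p}\,\frac{p}{p_0^2-p^2},\qquad A(p):=B(p)D(p).
\ee

\begin{theorem}\label{main}
Suppose that $\kappa\in(4,8)$ and $x\in(0,1)$. The series (\ref{block}) converges for all non-real $p$. For every integer $k\geq0$ and every $\Lambda>0$,
\be\label{integral}
\PP\{N\geq k\}=\frac1{2\pi i}\int_{\mathbb R+i\Lambda}Z(p)^{-k}\,D(p)\,\mathcal F_{h(p)}(x)\,\frac{2p\,\dd p}{p_0^2-p^2},
\ee
and for every non-real $p$,
\be\label{series}
\EE\big[Z(p)^N\big]=\sum_{n\in\mathbb Z}A(p+n)\,\mathcal F_{h(p+n)}(x).
\ee
The integral and the sum converge absolutely.
\end{theorem}

The case $k=1$ of (\ref{integral}) is the analog of Cardy's formula for a rectangle with free sides. The next theorem is a step in the proof and is of separate interest. It implies, for example, that the law of $N$ is log-concave.

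\begin{theorem}\label{bernoulli}
Suppose that $\kappa\in(4,8)$ and $x\in(0,1)$. Then $\EE[z^N]$ is an entire function with only real zeros, and $N$ is distributed as a sum of independent Bernoulli variables.
\end{theorem}

\begin{cor}\label{tall}
As $x\downarrow0$, we have $x^{-h(p)}\EE[Z(p)^N]\to A(p)$ locally uniformly in the strip $|\re p|<1/2$. In particular, if $\kappa\in(4,6)$, then $A(3p_0)>0$ and
\be
\PP\{N=0\}\sim A(3p_0)\,x^{(\kappa-4)^2/2\kappa}.
\ee
\end{cor}

We mention three checks at $\kappa=6$, none of which is used in the proofs. As $p\to1/2$, the terms $n=0,-1$ of (\ref{series}) give the leading term of (\ref{cardy}), including its constant. Corollary \ref{tall} gives $\EE N=(\sqrt3/4\pi)\log(1/x)+1/2+o(1)$, as in \cite{cardy01}. And for the square, estimating (\ref{integral}) by its residues at $h=0$, $1/3$, and $10/3$ gives $\PP\{N\geq2\}\approx0.0066$, in agreement with \cite{sk}.

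In section \ref{path}, we express $N$ through a diffusion on an interval and prove theorem \ref{bernoulli}. In section \ref{solutions}, we construct a family of solutions of the null-state PDE and an inversion formula for it. In section \ref{expansion}, we obtain (\ref{integral}, \ref{series}) with an undetermined coefficient, which we compute in section \ref{constant}. Appendix \ref{cft} identifies our solutions with the blocks (\ref{block}).

\subsection{An outline of the method}\label{outline}

We explore the loops with a Schramm-L\"owner evolution (SLE$_\kappa$) that starts at the lower left corner. Its tip supplies one null-state PDE. If we use the height of the unexplored rectangle as time, then this PDE is a heat equation on the bottom side, and $N$ counts the trips of a diffusion from the left end of that side to the right end.

The heat equation has solutions that are multiplied by a constant when the tip is continued once around the bottom side in the complex plane. Their boundary values are conformal blocks. The adjoint equation has similar solutions, and integration against them diagonalizes the effect of one trip. This proves (\ref{integral}), with $D$ replaced by the limit of an adjoint solution as the height tends to zero.

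Computing that limit is the main difficulty, because the series that define the solutions give no information there. We use the fact that the same adjoint solution, continued to the top side, describes a second diffusion. Probabilistic estimates on the two horizontal sides and Cauchy's theorem between them give a difference equation for the limit. Real-rootedness then shows that the periodic factor left free by this equation has no zeros, which forces it to be constant.

Several ingredients have precedents. The weights $h(p+n)$ belong to the spectrum of the two-boundary loop model predicted by Dubail, Jacobsen, and Saleur \cite{djs}. The contour in (\ref{integral}) is that of Ribault and Santachiara \cite{rs}. For a different observable, the bulk two-point function in a disk, sums like (\ref{series}) were found by the conformal bootstrap \cite{djnrs}, and Jin, Sun, and Wu \cite{jsw} derived integrals like (\ref{integral}) from a formal spectral resolution. The modulus serves as time in Zhan's annulus SLE$_\kappa$ \cite{zhan}. The elliptic form of the null-state PDE and series solutions of it are known \cite{flno,al}. Our adjoint equation is the Siegmund dual \cite{siegmund}. In CFT terms it has central charge $26-c_\kappa$, as in the coupling to Liouville gravity (see also \cite{cjsw}). Finally, the idea of fixing a structure constant by a difference equation from a degenerate operator is Teschner's \cite{teschner}.

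Below, $C$ and $c$ denote positive constants that may change from line to line. Subscripts $u,t,w,x$ on functions denote partial derivatives, and a dot denotes $\dd/\dd t$.

\section{The exploration path in elliptic coordinates}\label{path}

We use the following description of the boundary loops of CLE$_\kappa$. It is theorem 5.4 of \cite{sheffield}, whose hypotheses were proven in \cite{ig1,ig3}. Among the loops that touch $(-\infty,0)$, keep those whose contact points span a maximal interval. From each, take the arc that joins its extreme contact points without touching $(-\infty,0)$ in between. These arcs, taken in order, are the excursions away from $(-\infty,0]$ of an SLE$_\kappa(\kappa-6)$ curve $\eta$ from $0$ to $\infty$ with force point $0^-$.

All other parts of the loops that touch $(-\infty,0)$ lie on or to the left of the left boundary of $\eta$. By theorem 1.4 of \cite{ig1}, this boundary is an SLE$_{16/\kappa}$ with force points, whose weight on the side of $(0,\infty)$ is $8/\kappa-2$, so it does not meet $(0,\infty)$. Hence, $N$ is the number of excursions of $\eta$ that hit $(x,1)$.

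We need a second curve in section \ref{constant}, so we treat two cases together. In sections \ref{path}--\ref{expansion}, we fix
\be
a\in\{2-2g,\;g\}
\ee
and let $\eta$ be an SLE$_\kappa(\kappa a/2-2)$ from a point $w\in[0,x]$ to $\infty$, with its force point at $0$ on the left. The first value of $a$ gives the curve above, and the second gives ordinary SLE$_\kappa$.

We normalize the L\"owner maps to fix $0$, $1$, and $\infty$, where a swallowed point is replaced by the nearest end of the hull, and we continue to write $w$ and $x$ for the images of the tip and of $x$. The stochastic equations for SLE$_\kappa(\rho)$ hold with integrable drifts and no boundary terms (theorem 2.2 of \cite{ig1}). After a time change, they read
\be\label{sde}
\dd w=\sqrt2\,\dd\beta_\sigma+\Big(\frac aw-\frac g{1-w}\Big)\dd\sigma,\qquad \dd x=\frac{g\,x(1-x)}{w(1-w)(x-w)}\,\dd\sigma,
\ee
with $\beta$ a Brownian motion. Thus $w$ is an autonomous diffusion, reflected at zero, with scale density $w^{-a}(1-w)^{-g}$. It reaches one in finite time, when $\eta$ swallows the point $1$, and we stop there. Until then $w\leq x<1$, so $x$ increases strictly to one and the height $t$ decreases strictly to zero. The generator is
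\be\label{gen}
\mathcal Af=f_{ww}+\Big(\frac aw-\frac g{1-w}\Big)f_w+\frac{g\,x(1-x)}{w(1-w)(x-w)}f_x,
\ee
and $\mathcal Af=0$ is the null-state PDE at the tip (appendix \ref{cft}).

We now return to the rectangle. Let $q=e^{-\pi t}$, and define the position $u\in[0,1]$ of the tip on the bottom side by $w=x\,{\rm sn}^2(Ku\,|\,x)$, where $K=K(x)$. Let $\vartheta_1,\ldots,\vartheta_4$ be the Jacobi theta functions of argument $\pi u/2$ and nome $q$, with their $u$-independent factors removed. With $X:=e^{i\pi(u-1)}$ and up to constant phases,
\be\label{theta}
\vartheta_1,\vartheta_2=X^{-1/2}\prod_{n\geq0}(1\pm q^{2n}X)(1\pm q^{2n+2}/X),\qquad
\vartheta_4,\vartheta_3=\prod_{n\geq0}(1\pm q^{2n+1}X)(1\pm q^{2n+1}/X).
\ee
We choose the phases so that all four are positive for $0<u<1$, and we set
\be\label{mdef}
m(u,t):=\vartheta_1^{2a-1}(\vartheta_2\vartheta_3)^{2g-1}\vartheta_4^{3-2a-2g}.
\ee

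\begin{lem}\label{elliptic}
In the coordinates $(u,t)$, we have $w_u^2\,\mathcal Af=m^{-1}(mf_u)_u-\pi gf_t$.
\end{lem}

\begin{proof}
We use the classical identities $w_u^2=4K^2w(1-w)(x-w)$ and $\pi\dot x=-4K^2x(1-x)$. They show that $\pi w_t/w_u$ has simple poles of residue two at the zeros of $\vartheta_2$, and no other poles. This function is odd, has period two, and changes by a constant under $u\mapsto u+2it$. The same is true of $2(\log\vartheta_2)_u$, so the two functions are equal. Therefore, $w_u^2$ times the last term of (\ref{gen}) is $-\pi gf_t+2g(\log\vartheta_2)_uf_u$. The other terms give $f_{uu}+\big(\log[w^a(1-w)^g/w_u]\big)_uf_u$. Up to factors that depend only on $t$, we have $w=\vartheta_1^2/\vartheta_4^2$, $1-w=\vartheta_3^2/\vartheta_4^2$, and $w_u=\vartheta_1\vartheta_2\vartheta_3/\vartheta_4^3$, and the lemma follows.
\end{proof}

\begin{defn}
We let $U_t\in[0,1]$ be the position of the tip when the height equals $t$. This process runs in the direction of decreasing $t$, and $\PP_{u,t}$ is its law when started at $(u,t)$. A \emph{passage} is a trip of $U$ from one endpoint of $[0,1]$ to the other. The first passage begins at the first visit to an endpoint, and each later one begins when the previous one ends. We let $M$ be the total number of completed passages.
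\end{defn}

Under $\PP_{0,t}$, the number of passages from zero to one is the number of excursions of $\eta$ that hit $(x,1)$. We call it $N$ for either value of $a$. The interval $(x,1)$ grows with $t$, so $\PP_{0,t}\{N\geq k\}$ is a non-decreasing function of $t$.

There is a convenient way to construct $U$. Write $m=m_0e^{2b}$, where $m_0=|2\sin(\pi u/2)|^{2a-1}|2\cos(\pi u/2)|^{2g-1}$ and $b(u,t)$ is smooth, even, and of period two in $u$. Both $m_0$ and $1/m_0$ are locally integrable, so $\mathcal L_0=(\pi gm_0)^{-1}\partial_um_0\partial_u$ generates a regular diffusion on $\mathbb R$. We weight its paths between heights $t$ and $t'<t$ by the martingale
\be\label{girsanov}
\exp\Big(b(\hat U_{t'},t')-b(\hat U_t,t)-\int_{t'}^tV(\hat U_\tau,\tau)\,\dd\tau\Big),\qquad V:=e^{-b}(\mathcal L_0-\partial_t)e^b,
\ee
where $V$ is smooth and periodic in $u$. The result is a continuous strong Markov process $\hat U$ on $\mathbb R$ that is symmetric under reflection in each integer. Its distance to $2\mathbb Z$ has the law of $U$. Indeed, by lemma \ref{elliptic} and It\^o's formula, $y=\sin^2(\pi U/2)$ and $\sin^2(\pi\hat U/2)$ solve the same stochastic equation. Its drift is smooth, and its diffusion coefficient is a multiple of $\sqrt{y(1-y)}$, so the Yamada-Watanabe theorem gives uniqueness.

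\begin{lem}\label{tail}
For each $T>0$, we have $\PP_{u,t}\{M\geq k\}\leq Ce^{-ck^2}$ uniformly in $u\in[0,1]$ and $t\leq T$. Consequently, $\EE_{u,t}[\lambda^M]\leq Ce^{C\log^2\lambda}$ for all $\lambda\geq1$. Furthermore, $(1-U_t)/t\to\infty$ almost surely as $t\downarrow0$.
\end{lem}

\begin{proof}
Fix a small $\delta>0$, and suppose that $U_t=1$. If $t\leq2\delta$, then the scale function of $w$ shows that $U$ ever returns to zero with probability at most $C(1-x)^{1-g}\leq Ce^{-c/\delta}$. At heights above $\delta$, (\ref{theta}) gives $|(\log m)_u|\leq C/\delta$ on $[1/3,2/3]$. So if $t\geq2\delta$ and $c'$ is a small constant, then $U$ reaches zero within time $c'\delta$ with probability at most $Ce^{-c/\delta}$.

At most $T/c'\delta$ passages last longer than $c'\delta$. By the strong Markov property, the probability of $k$ passages from one to zero is therefore at most $2^k(Ce^{-c/\delta})^{k-T/c'\delta}$. The choice $T/c'\delta=k/2$ proves the first claim, and the second follows by summation.

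For the last claim, let $\xi=\log[(1-w)/(1-x)]$. By (\ref{sde}), its martingale part has quadratic variation $2\int(1-w)^{-2}\dd\sigma$. This integral diverges at the final time, because otherwise $\log(1-w)$ would have a finite limit. The drift of $\xi$ is
\be
\frac{g-1}{(1-w)^2}-\frac a{w(1-w)}+\frac{gx}{w(1-w)(x-w)}\geq\frac{2g-1-o(1)}{(1-w)^2}\quad\text{as $w\to1$}.
\ee
Because $2g>1$, the law of large numbers for martingales gives $\xi\to\infty$. Finally, $e^{-\xi}={\rm dn}^2(K(1-u))$ and $|(\log{\rm dn})'|\leq1$, so $\xi\leq2K(x)(1-u)=2K(1-x)(1-u)/t$. Since $K(1-x)\to\pi/2$, the claim follows.
\end{proof}

The next lemma contains theorem \ref{bernoulli}.

\begin{lem}\label{zeros}
For either value of $a$, all zeros of $\EE_{0,t}[z^N]$ lie in $(-\infty,0]$, and $N$ is distributed as a sum of independent Bernoulli variables.
\end{lem}

\begin{proof}
By lemma \ref{tail}, $\hat U$ eventually stays in one of the intervals $(2n-1,2n+1)$. Let $\pi_n$ be the probability that this is the $n$th interval when $\hat U$ starts at $(0,t)$. By reflection symmetry and the strong Markov property, the directions in which $\hat U$ moves during the passages are independent fair signs, given $U$. If the last passage ends at an odd integer, then one more fair sign selects the final interval. Thus $2n$ is a sum of $2N$ such signs, and
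\be\label{unfold}
\sum_{n\in\mathbb Z}\pi_n\zeta^n=\EE_{0,t}[z^N],\qquad z=\frac{2+\zeta+\zeta^{-1}}4,
\ee
for all $\zeta\neq0$.

For integers $k_1<\dots<k_r$ and $n_1<\dots<n_r$, the Karlin-McGregor theorem \cite{km} identifies $\det(\pi_{n_l-k_j})$ with the probability that independent copies of $\hat U$ started at $2k_1,\ldots,2k_r$ end in the intervals $n_1,\ldots,n_r$ without meeting. (We apply it at a height $t'>0$ and send $t'\downarrow0$.) All of these minors are therefore non-negative. By Edrei's theorem \cite{edrei}, the generating function of a non-geometric sequence with this property has the form
\be
C\zeta^ke^{\gamma\zeta+\gamma'/\zeta}\prod_l\frac{(1+\alpha_l\zeta)(1+\alpha_l'/\zeta)}{(1-\beta_l\zeta)(1-\beta_l'/\zeta)},\qquad \gamma,\gamma',\alpha_l,\alpha_l',\beta_l,\beta_l'\geq0.
\ee
So (\ref{unfold}) vanishes only if $\zeta<0$, in which case $z\leq0$. By lemma \ref{tail}, $\EE_{0,t}[z^N]$ is entire of order zero. Hadamard's theorem now writes it as $\prod_l(1-\varpi_l+\varpi_lz)$ with $\varpi_l\in(0,1]$.
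\end{proof}

Together with the null-state PDE, we study its dual. The two equations are the cases $\epsilon=+1$ and $\epsilon=-1$ of
\be\label{E}
\epsilon\,\pi g\,f_t=m^{-\epsilon}(m^\epsilon f_u)_u.
\ee
We call $m^\epsilon f_u$ the \emph{flux} of $f$. For a solution on $[0,1]$, we require that $f$, its flux, and their $t$-derivatives are continuous up to the endpoints. A solution is \emph{Neumann at} $j\in\{0,1\}$ if its flux vanishes at $u=j$. If $f$ solves the null-state PDE and $R$ solves the dual PDE, then
\be\label{green}
\partial_t(R_uf)=\partial_u\Big(R_tf+\frac{(m^{-1}R_u)(mf_u)}{\pi g}\Big).
\ee
This identity says that $R_u$ is a density transported by $U$, in the following sense.

\begin{lem}\label{transport}
Let $j\in\{0,1\}$, let $R$ be a dual solution that is Neumann at $1-j$, and let $\rho=(-1)^jR_u$. Let $\tau$ be the height at the first visit of $U$ to $1-j$, with $\tau=0$ if there is none. For $0<t'<T$ and bounded Borel functions $\varphi$ and $H$, set
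\be
f(u,t):=\EE_{u,t}[\varphi(\tau);\tau>t']+\EE_{u,t}[H(U_{t'});\tau\leq t'].
\ee
Then
\be\label{transporteq}
\int_0^1\rho(u,T)f(u,T)\,\dd u+\int_{t'}^TR_t(j,t)f(j,t)\,\dd t=\int_0^1\rho(u,t')H(u)\,\dd u+\int_{t'}^TR_t(1-j,t)\varphi(t)\,\dd t.
\ee
\end{lem}

\begin{proof}
Both sides integrate $(\varphi,H)$ against finite complex measures, and $U_{t'}$ has no atoms. So we may assume that $\varphi$ is smooth and vanishes near $t'$, and that $H$ is smooth, vanishes near $1-j$, and is constant near $j$. If $\mathcal P_{t,t'}$ are the transition operators of $U$ killed at $1-j$, then
\be
f(\cdot,t)-\varphi(t)=\mathcal P_{t,t'}H-\int_{t'}^t\dot\varphi(t'')\,\mathcal P_{t,t''}1\,\dd t''.
\ee
By (\ref{girsanov}) and the Feynman-Kac formula, $\psi=e^b(f-\varphi)$ is thus the mild solution in $L^2([0,1],m_0)$ of
\be
\dot\psi=(\mathcal L_0-V)\psi-\dot\varphi\,e^b,\qquad\psi(t')=e^bH.
\ee
Here $\mathcal L_0$ is self-adjoint, with the boundary conditions $m_0\psi_u=0$ at $j$ and $\psi=0$ at $1-j$. The initial value is in its domain, and both $V$ and the source are smooth in $t$. Hence $\psi$ is continuously differentiable in $t$ and takes values in that domain (theorem 6.1.5 of \cite{pazy}). In particular, $f$ solves the null-state PDE, $f$ and $mf_u$ are absolutely continuous in $u$, $mf_u=0$ at $j$, and $f=\varphi$ at $1-j$. We integrate (\ref{green}) over $[0,1]\times[t',T]$. The product of the fluxes vanishes at both endpoints, and what remains is (\ref{transporteq}).
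\end{proof}

\section{Construction of quasi-periodic solutions}\label{solutions}

For either value of $a$, we set
\be\label{genparams}
a_0:=a,\qquad a_1:=g,\qquad p_0:=\frac{a_0+a_1-1}2,\qquad s:=p-p_0,\qquad h:=\frac{p^2-p_0^2}g=\frac{s(s+2p_0)}g,
\ee
\be\label{chi}
\chi_j:=\frac{\Gamma(a_j)\,\Gamma(1-a_{1-j})}{\Gamma(a_j+s)\,\Gamma(1-a_{1-j}-s)},\qquad Z:=\chi_0\chi_1=\frac{\cos2\pi p+\cos\pi(a_0-a_1)}{2\sin\pi a_0\,\sin\pi a_1}.
\ee
For $a=2-2g$, this agrees with (\ref{params}). Each $\chi_j$ is an even entire function of $p$ with only real zeros. We use the following fact twice:
\be\label{nonres}
\text{if $p\notin\mathbb R$ and $h(p')-h(p)$ is a nonzero integer, then $Z(p')\neq Z(p)$.}
\ee
Indeed, equality would make one of $p'\pm p$ an integer. Their product is real and nonzero, so both would be real.

Near $u=j$, the function $m$ is $|u-j|^{2a_j-1}$ times a non-vanishing even holomorphic function of $u-j$. We continue $m$ analytically from $(0,1)$ into the strip $0<\im u<t$, where $|q|<|X|<1$. Our first lemma solves (\ref{E}) in the $u$ direction.

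\begin{lem}\label{sideways}
Let $0<r'<r<1$, and fix a finite polygonal path in the region $r<|X|\leq1$. At its initial point, prescribe $f$ and its flux so that, after division by $q^{\epsilon h}$, they are holomorphic and bounded by one in $|q|<r$. Then (\ref{E}) has a unique solution of this form along the path. After the same division, the solution and its flux are bounded by $Ce^{C|p|}$ in $|q|<r'$. Uniqueness also holds among solutions that are holomorphic in $\re t>0$. Near $u=j$, the solution has the form
\be\label{frob}
f=f_1+(u-j)^{1-\epsilon(2a_j-1)}f_2,
\ee
with $f_1$ and $f_2$ even and holomorphic in $u-j$. It is Neumann at $j$ if and only if $f_2=0$.
\end{lem}

\begin{proof}
With $k$ the flux, (\ref{E}) is the system $f_u=m^{-\epsilon}k$, $k_u=\epsilon\pi g\,m^\epsilon f_t$, and we solve it by Picard iteration. The function $\sup_{|q|<r}(|m|+|m|^{-1})$ is integrable along the path, even at integers, because $|2a_j-1|<1$. The terms of order $2n$ and $2n+1$ contain at most $n+1$ derivatives in $t$. After division by $q^{\epsilon h}$, each derivative acts as $-\pi(q\partial_q+\epsilon h)$. By Cauchy's estimate, it costs a factor $C(n+1+|h|)$ if we shrink the radius by $(r-r')/(n+1)$. The Picard series is therefore dominated by
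\be
\sum_{n\geq0}\frac{C^{n+1}(n+1+|h|)^{n+1}}{(2n)!}\leq Ce^{C|h|^{1/2}}\leq Ce^{C|p|}.
\ee
The same estimate, on disks in $q$ or in $t$, proves uniqueness. If we start the iteration at $u=j$, then data with zero flux produce only terms of the first type in (\ref{frob}), and data with zero value produce only terms of the second type.
\end{proof}

Next, we let $Y:=q/X$, so that the bottom and top sides of the strip are $|X|=1$ and $|Y|=1$.

\begin{lem}\label{floquet}
For $p\notin\mathbb R$, equation (\ref{E}) has a unique solution of the form
\be\label{Psi}
\Psi^\epsilon(u,t)=X^{-\epsilon s}q^{\epsilon h}H^\epsilon(X,Y),\qquad H^\epsilon(0,0)=1,
\ee
with $H^\epsilon$ holomorphic in $|X|,|Y|<1$. It is holomorphic in $p$, and $H^\epsilon$ is bounded on each smaller bidisk, uniformly in $|\im p|\geq\Lambda$ for any $\Lambda>0$. The solution $\Psi^-$ also exists, is unique, and is holomorphic in $p$ for $|\re p|<1/2$.
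\end{lem}

\begin{proof}
By (\ref{theta}), $m$ is a constant times $X^{-2p_0}\hat m(X,Y)$, where $\hat m$ is holomorphic and non-vanishing on the bidisk and $\hat m(0,0)=1$. Multiplication by $m^{\epsilon/2}$ removes the first-order term of (\ref{E}). So if we write $\hat m^{\epsilon/2}H^\epsilon=\sum c_{kl}X^kY^l$, then (\ref{E}) becomes
\be\label{recursion}
d_{kl}\,c_{kl}=\sum_{(k',l')\neq(0,0)}\mathcal V_{k'l'}\,c_{k-k',l-l'},\qquad d_{kl}:=(k-l)^2-2\epsilon p(k-l)-\epsilon gl,
\ee
where $\sum\mathcal V_{kl}X^kY^l$ is holomorphic on the bidisk and does not depend on $p$.

Fix $r<1$, let $\nu=\sum|\mathcal V_{kl}|r^{k+l}$, and list the indices in order of total degree. At each index $(k,l)\neq(0,0)$, the running maximum of $|c_{kl}|r^{k+l}$ grows by a factor of at most $\max(1,\nu/|d_{kl}|)$. If $|\im p|\geq\Lambda$, then $|d_{kl}|\geq\min(2\Lambda,g)$. Moreover, $|d_{kl}|\leq\nu$ forces $|k-l|\leq\nu/2\Lambda$, and for each value of $k-l$ it leaves at most $1+2\nu/g$ values of $l$. Hence $|c_{kl}|r^{k+l}$ is bounded uniformly in $k$, $l$, and $p$. If $\epsilon=-1$ and $|\re p|\leq1/2-\delta$, then $\re d_{kl}\geq2\delta(k-l)^2+gl$, and the same argument applies.
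\end{proof}

Lemma \ref{sideways} extends $\Psi^\epsilon$ continuously to the real axis. From these boundary values we build solutions adapted to the passages of $U$.

\begin{lem}\label{pairs}
For $p\notin\mathbb R$ and $j\in\{0,1\}$, there are solutions $\phi^j$ of the null-state PDE and $R^j$ of the dual PDE on $[0,1]$, holomorphic in $p$, with the following properties. We write $F^j(t):=\phi^j(j,t)$ and $S^j(t):=R^j(j,t)$.
\begin{enumerate}
\item\label{it1} Both $\phi^j$ and $R^j$ are Neumann at $j$. We have $F^j=q^h(1+O(q))$, $S^j=q^{-h}(1+O(q))$, and
\be\label{bvalues}
\phi^j(1-j,t)=\chi_jF^{1-j}(t),\qquad R^{1-j}(j,t)=\chi_jS^j(t).
\ee
\item\label{it2} The functions $q^{-h}\phi^j$ and $q^hR^j$ and their fluxes are holomorphic in $|q|<1$. They are bounded by $Ce^{C|p|}$ for $|q|\leq r<1$ and $|\im p|\geq\Lambda$.
\item\label{it3} Property \ref{it1} determines these solutions, even among formal series $q^{\pm h}\sum_{n\geq0}q^nf_n(u)$. In particular, they are even in $p$.
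\item\label{it4} For $u\in[0,1]$, both $\Psi^-(u,t)$ and $\Psi^-(2-u,t)$ are linear combinations of $R^0$ and $R^1$ with coefficients that depend only on $p$. Also, $\Psi^-(1,t)=\gamma_1S^1(t)$, where
\be\label{gamma}
\gamma_j:=4^{-s}\frac{\Gamma(1+2p)\,\Gamma(a_j)}{\Gamma(1+s+2p_0)\,\Gamma(a_j+s)}.
\ee
\item\label{it5} If $a=g$, then $R^j$ extends holomorphically to $|\re p|<1/2$, and $R^j=1$ at $p=p_0$.
\end{enumerate}
\end{lem}

\begin{proof}
At $q=0$ and with $y=\sin^2(\pi u/2)$, the null-state PDE for $q^h\varphi(y)$ reduces to
\be\label{hyp}
y(1-y)\varphi''+[a_0(1-y)-a_1y]\varphi'+s(s+2p_0)\varphi=0.
\ee
The dual PDE for $q^{-h}\varphi(y)$ reduces to the same equation after the substitution
\be\label{subst}
(s,a_0,a_1)\mapsto(-s,1-a_0,1-a_1).
\ee
The normalized solution of (\ref{hyp}) that is Neumann at $j$ is ${}_2F_1(-s,s+2p_0;a_j;|y-j|)$. By Gauss's formula, its value at $1-j$ is $\chi_j$. The substitution (\ref{subst}) exchanges $\chi_0$ and $\chi_1$.

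At $q=0$, the function $q^h\Psi^-$ equals
\be
X^s(1+X)^{-2s}\,{}_2F_1\Big(s,\,s+a_0;\,1+2p;\,\frac{4X}{(1+X)^2}\Big).
\ee
Its value at $u=1$ is $\gamma_1$, and by symmetry its value at $u=0$ is $e^{-i\pi s}\gamma_0$. The endpoint values for $\Psi^+$ follow from (\ref{subst}). By Stirling's formula, these values, the $\chi_j$, and all of their reciprocals are $O(e^{C|p|})$ for $|\im p|\geq\Lambda$.

Equation (\ref{E}) is invariant under $u\mapsto-u$ and $u\mapsto2-u$. By (\ref{frob}), the two solutions
\be\label{combos}
\Psi^\epsilon(-u,t)-e^{-2\pi i\epsilon a_0}\Psi^\epsilon(u,t),\qquad \Psi^\epsilon(2-u,t)-e^{2\pi i\epsilon a_1}\Psi^\epsilon(u,t)
\ee
on $[0,1]$ are Neumann at zero and at one respectively. Because $\Psi^\epsilon(u+2,t)=e^{-2\pi i\epsilon s}\Psi^\epsilon(u,t)$, the value of either solution at an endpoint $j$ is a constant multiple of $\Psi^\epsilon(j,t)$. At its own Neumann endpoint, this multiple is nonzero. We normalize (\ref{combos}) there to define $\phi^j$ and $R^j$. The constants in (\ref{bvalues}) may then be read off at $q=0$, which proves property \ref{it1}.

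Property \ref{it2} follows from lemmas \ref{sideways} and \ref{floquet}, with the path started at a point where $|X|=\sqrt r$. The relations (\ref{combos}) can be solved for $\Psi^\epsilon(u,t)$ and $\Psi^\epsilon(2-u,t)$ unless $s+a_0+a_1\in\mathbb Z$, which gives property \ref{it4}. If $a=g$ and $|\re p|<1/2$, then all arguments in (\ref{gamma}) have positive real part, so the normalization is holomorphic. Also, $\Psi^-=1$ at $s=0$ by uniqueness. This gives property \ref{it5}.

For property \ref{it3}, suppose that two formal pairs with property \ref{it1} first differ at order $n$, so $n\geq1$. The two differences at that order solve (\ref{hyp}), or its dual, with $h$ replaced by $h(p')=h+\epsilon n$. They are multiples of the Neumann solutions, not both zero, and they obey (\ref{bvalues}). This forces $Z(p')=Z(p)$, which contradicts (\ref{nonres}).
\end{proof}

For $a=2-2g$, property \ref{it3} and a computation in the Virasoro algebra (lemma \ref{virasoro} in appendix \ref{cft}) give
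\be\label{identify}
16^hF^0(t)=\mathcal F_h(x).
\ee
The nome $q$ is a holomorphic function of $x$ that maps the unit disk into itself, so this proves that (\ref{block}) converges.

By evenness, we may regard our solutions as functions of $h$, and we then display $h$ as a subscript. Let $\mathcal C_\Lambda$ be the parabola $h(\mathbb R+i\Lambda)$, oriented by increasing $\re p$, and let $\mathcal D_\Lambda=\{h(p)\,|\,\im p\geq\Lambda\}$ be its exterior. The set $\mathcal D_\Lambda$ does not contain zero and is stable under $h\mapsto h-1$. The next lemma is a version of Laplace inversion in which $F^j_h$ replaces $q^h$ and $\dot S^j_h/\pi h$ replaces $q^{-h}$.

\begin{lem}\label{inversion}
Let $j\in\{0,1\}$, let $T>0$, and let $f$ be bounded and measurable on $[T,\infty)$. Suppose that
\be
\hat f_T(h):=\frac1{\pi h}\int_T^\infty f(t)\,\dot S^j_h(t)\,\dd t
\ee
continues analytically from $\re h<-p_0^2/g$ to a neighborhood of $\mathcal D_\Lambda$, with $|\hat f_T(h)|\leq Ce^{\pi T\re h+C|p|}$ on $\mathcal D_\Lambda$. Then for almost every $t>T$,
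\be\label{inveq}
f(t)=\frac1{2i}\int_{\mathcal C_\Lambda}\hat f_T(h)\,F^j_h(t)\,\dd h.
\ee
\end{lem}

\begin{proof}
We begin with an orthogonality relation. Suppose that $h$ and $h'=h+n$ are in $\mathcal D_\Lambda$, with $n$ a positive integer, and let $\omega_j$ be the constant term of the Laurent series $F^j_h\dot S^j_{h'}$ in $q$. We integrate (\ref{green}) over $[0,1]$ for the pairs $(R^1_{h'},\phi^0_h)$ and $(R^0_{h'},\phi^1_h)$. The $t$-derivative of a Laurent series has no constant term, so (\ref{bvalues}) gives
\be
\chi_0(h)\,\omega_1=\chi_0(h')\,\omega_0,\qquad\chi_1(h')\,\omega_1=\chi_1(h)\,\omega_0.
\ee
By (\ref{nonres}), $\omega_0=\omega_1=0$.

Write $F^j_h=\sum_{n\geq0}\alpha_n(h)q^{h+n}$ and $J_h:=\dot S^j_h/\pi h=q^{-h}(1+O(q))$. The orthogonality relation says that the unitriangular coefficient matrices of the families $(J_{h-n})_{n\geq0}$ and $(F^j_{h-n})_{n\geq0}$ are inverse to each other. Multiplying them in the opposite order gives
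\be\label{exponential}
q^{-h}=\sum_{n\geq0}\alpha_n(h-n)\,J_{h-n}(t).
\ee
For every $r<1$, lemma \ref{pairs} gives $|\alpha_n(h-n)|\leq Cr^{-n}e^{C|p|+C\sqrt n}$, and for $t\geq T$ it gives $|J_{h-n}(t)|\leq Cq^{n-\re h}e^{C|p|+C\sqrt n}$. We take $r>e^{-\pi T}$. Then (\ref{exponential}) converges absolutely, and
\be\label{laplace}
\mathcal L(h):=\int_T^\infty f(t)e^{\pi ht}\,\dd t=\sum_{n\geq0}\alpha_n(h-n)\,\hat f_T(h-n).
\ee
The right side continues this Laplace transform to $\mathcal D_\Lambda$, with $|\mathcal L(h)|\leq Ce^{\pi T\re h+C|p|}$.

Let $T<T'<t$, and choose a vertical line to the left of $\mathcal C_\Lambda$. The function $e^{-\pi T'h}\mathcal L(h)$ is bounded on this line and on $\mathcal C_\Lambda$, and it is $O(e^{C|h|^{1/2}})$ between them. By the Phragm\'en-Lindel\"of principle, it is bounded between them. Hence, in the absolutely convergent Laplace inversion formula for the second primitive of $f$, we may bend the line onto $\mathcal C_\Lambda$. Differentiating twice gives $f(t)=(2i)^{-1}\int_{\mathcal C_\Lambda}q^h\mathcal L(h)\,\dd h$ almost everywhere.

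We insert (\ref{laplace}), replace $h$ by $h+n$ in the $n$th term, and move the contour $\mathcal C_\Lambda-n$ back to $\mathcal C_\Lambda$. Summing over $n$ gives (\ref{inveq}). The bounds above justify each of these steps because $t>T$.
\end{proof}

\section{An expansion for the crossing probabilities}\label{expansion}

The series of section \ref{solutions} say nothing about the limit $t\downarrow0$. We control the dual solutions there with lemma \ref{transport}. Let $\rho_j:=(-1)^j\partial_uR^{1-j}$ and $|\rho|:=|\rho_0|+|\rho_1|$.

\begin{lem}\label{mass}
Wherever the $R^j$ are defined, the limit
\be\label{Ldef}
L(p):=\lim_{t\downarrow0}S^1(t)
\ee
exists and is an even holomorphic function of $p$, and the $R^j$ remain bounded on $[0,1]$ as $t\downarrow0$. For all $T,\Lambda>0$,
\be\label{Lbound}
|L(p)|+\int_0^T\big(|\dot S^0|+|\dot S^1|\big)\dd t\leq Ce^{\pi T\re h+C|p|+C(\im p)^2}\quad\text{if $|\im p|\geq\Lambda$}.
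\ee
Furthermore, suppose that $\omega(u,t)\geq0$ is bounded and that $\omega(U_t,t)\to0$ in probability as $t\downarrow0$, from every starting point. Then
\be\label{escape}
\int_0^1|\rho|(u,t)\,\omega(u,t)\,\dd u\to0\quad\text{as $t\downarrow0$}.
\ee
\end{lem}

\begin{proof}
Fix $0<t'<T$. In view of (\ref{bvalues}), lemma \ref{transport} says the following for each $j$. Start $U$ from the complex measure $\rho_j(u,T)\,\dd u$ at height $T$, together with the source $\chi_j\dot S^j\dd t$ at the endpoint $j$. Stop it at the endpoint $1-j$ or at height $t'$. The stopped process then has the distribution $\dot S^{1-j}\dd t$ at that endpoint and $\rho_j(u,t')\,\dd u$ at height $t'$.

The source in each of these two identities is $\chi_j$ times an output of the other, so we may substitute them into one another repeatedly. Let $\lambda=\max(1,|\chi_0|,|\chi_1|)$. After $n$ substitutions, the term that still contains a source has total variation at most
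\be
\lambda^n\sup_{u,\,t\leq T}\PP_{u,t}\{M\geq n-1\}\int_{t'}^T\big(|\dot S^0|+|\dot S^1|\big)\dd t,
\ee
which tends to zero by lemma \ref{tail}. The other terms describe paths that start at height $T$ and collect a factor $\chi_0$ or $\chi_1$ at each of at most $M+1$ arrivals. Therefore,
\begin{align}
\label{mass1}\int_0^1|\rho|(u,t')\,\omega(u,t')\,\dd u&\leq\int_0^1|\rho|(u,T)\,\EE_{u,T}\big[\lambda^{M+1}\omega(U_{t'},t')\big]\dd u,\\
\label{mass2}\int_{t'}^T\big(|\dot S^0|+|\dot S^1|\big)\dd t&\leq\int_0^1|\rho|(u,T)\,\EE_{u,T}\big[(M+1)\lambda^M\big]\dd u.
\end{align}
By lemma \ref{tail}, the right sides are bounded uniformly in $t'$ and locally uniformly in $p$. So the limit (\ref{Ldef}) exists and is holomorphic, and the case $\omega=1$ bounds the $R^j$. Dominated convergence in (\ref{mass1}) gives (\ref{escape}). Finally, $\lambda\leq C(1+|p|)^Ce^{\pi|\im p|}$ by Stirling's formula, so (\ref{mass2}) and lemmas \ref{tail} and \ref{pairs} give (\ref{Lbound}).
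\end{proof}

\begin{lem}\label{expand}
For either value of $a$, all $t,\Lambda>0$, and all integers $k$,
\be\label{preintegral}
\PP_{0,t}\{N\geq k\}=-\frac1{2\pi i}\int_{\mathcal C_\Lambda}Z^{-k}\chi_1L\,F^0_h(t)\,\frac{\dd h}h.
\ee
Furthermore, with $B$ given by (\ref{Adef}) and $p_0$ by (\ref{genparams}), we have for all $p\notin\mathbb R$
\be\label{preseries}
\EE_{0,t}\big[Z(p)^N\big]=\sum_{n\in\mathbb Z}(B\chi_1L)(p+n)\,F^0_{h(p+n)}(t).
\ee
The integral and the sum converge absolutely.
\end{lem}

\begin{proof}
Absolute convergence follows from lemma \ref{pairs} and (\ref{Lbound}) with $T<t$.

We first take $k\geq1$. For $n\geq0$, let $j=j(n)$ be zero if $n$ is odd and one if $n$ is even. For $n\geq1$, let $f_n(u,t)$ be the probability that $U$, started at $(u,t)$, reaches $1-j$ and then completes $n-1$ further passages. Set $P_n(t)=f_n(j,t)$ and $P_0=1$, so that $P_{2k-1}(t)=\PP_{0,t}\{N\geq k\}$.

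We apply lemma \ref{transport} between heights $T$ and $T_1>T$, with $R=R^{1-j}$, $\varphi=P_{n-1}$, and $H=f_n(\cdot,T)$. The Markov property gives $f=f_n$. For $\re h<-p_0^2/g$, we may send $T_1\to\infty$ and obtain
\be\label{step}
\chi_j\int_T^\infty P_n\dot S^j\,\dd t=\int_0^1\rho_j(u,T)f_n(u,T)\,\dd u+\int_T^\infty P_{n-1}\dot S^{1-j}\,\dd t,\qquad\int_T^\infty P_0\dot S^1\,\dd t=-S^1(T).
\ee
By induction and lemma \ref{pairs}, each $P_n$ satisfies the hypothesis of lemma \ref{inversion} with $j=j(n)$, for every $T>0$.

The event that defines $f_n$ includes a visit to $u=1$, and $U$ makes no such visit at small heights (lemma \ref{tail}). Hence (\ref{escape}) applies with $\omega=f_n$, and (\ref{step}) shows that as $T\downarrow0$,
\be
(\hat P_0)_T\to-\frac L{\pi h},\qquad(\hat P_{2k-1})_T\to-\frac{L}{\pi h}\,\chi_1Z^{-k}.
\ee
For $T<T_0<t$, the difference $(\hat P_n)_T-(\hat P_n)_{T_0}$ is controlled by (\ref{Lbound}) at height $T_0$. So we may send $T\downarrow0$ in (\ref{inveq}) by dominated convergence. For $n=2k-1$, this proves (\ref{preintegral}) for almost every $t$. Its left side is monotone and its right side is continuous, so it holds for all $t$. For $n=0$, we obtain
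\be\label{one}
1=-\frac1{2\pi i}\int_{\mathcal C_\Lambda}L\,F^1_h(t)\,\frac{\dd h}h.
\ee

Next, we take $k\leq0$. If we replace $F^1_h(t)$ by $\phi^1_h(u,t)$ in (\ref{one}), then the right side becomes a solution of the null-state PDE that is holomorphic in $\re t>0$, with value one and flux zero at $u=1$. By lemma \ref{sideways}, it equals one for all $u$. At $u=0$, this is (\ref{preintegral}) with $k=0$. In that identity, we replace $F^0_h$ by $\phi^0_h$ and evaluate at $u=1$, which gives (\ref{one}) with an extra factor $Z$. Repeating these two steps proves (\ref{preintegral}) for all $k\leq0$.

Finally, we prove (\ref{preseries}). As $h$ runs over $\mathcal C_\Lambda$, $Z$ runs over an ellipse that surrounds zero, and these ellipses expand with $\Lambda$. The function
\be
I_\Lambda(z):=-\frac1{2\pi i}\int_{\mathcal C_\Lambda}\frac{Z-1}{Z-z}\,\chi_1L\,F^0_h(t)\,\frac{\dd h}h
\ee
is holomorphic off the ellipse. Expanding at $z=0$ and at $z=\infty$ and using (\ref{preintegral}), we find that it equals $\EE_{0,t}[z^N]$ inside the ellipse and zero outside. By evenness, we may assume that $\im p>0$. If $z=Z(p)$ and $0<\Lambda<\im p<\Lambda'$, then $\EE_{0,t}[z^N]=I_{\Lambda'}(z)-I_\Lambda(z)$. The poles between the two contours are the points $p+n$, and their residues are the terms of (\ref{preseries}).
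\end{proof}

For a tall rectangle, one term of (\ref{preseries}) dominates. We need this fact on the real axis too, where (\ref{preseries}) is not available.

\begin{lem}\label{limit}
Suppose that $\chi_1L$ extends holomorphically to the strip $|\re p|<1/2$. Then $q^{-h}\EE_{0,t}[Z^N]\to B\chi_1L$ as $t\to\infty$, locally uniformly in that strip.
\end{lem}

\begin{proof}
The function $B$ is holomorphic in the strip, and so is $\Delta_t:=q^{-h}\EE_{0,t}[Z^N]-B\chi_1L$. Consider the boundary of a rectangle $|\re p|\leq1/2-\delta$, $|\im p|\leq1/\delta$. There we have $\re[h(p+n)-h(p)]\geq2\delta n^2/g$. So where $|\im p|\geq\Lambda$, (\ref{preseries}) gives $|\Delta_t|\leq C_\Lambda q^\mu$ for large $t$, and the exponent $\mu=\min(1,2\delta/g)$ does not depend on $\Lambda$.

Choose $y>0$ so large that $Z(iy)\geq|Z|$ on the rectangle. Then $|\EE_{0,t}[Z^N]|\leq\EE_{0,t}[Z(iy)^N]=O(q^{h(iy)})$, so $|\Delta_t|\leq Cq^{-C}$ on the whole boundary. Seen from a compact set inside the rectangle, the boundary arcs with $|\im p|<\Lambda$ have harmonic measure at most $\varepsilon$, where $\varepsilon\to0$ as $\Lambda\to0$. The two-constants theorem gives $|\Delta_t|\leq C_\Lambda'q^{\mu(1-\varepsilon)-C\varepsilon}$ on that set. For small $\Lambda$, the exponent is positive.
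\end{proof}

\begin{lem}\label{nonzero}
If $a=g$, then $L$ is holomorphic and has no zeros in $|\re p|<1/2$, and $L(p_0)=1$.
\end{lem}

\begin{proof}
Lemmas \ref{pairs} and \ref{mass} show that $L$ is holomorphic in the strip and that $L(p_0)=1$. Here $Z=\cos^2\pi p/\sin^2\pi g$, which avoids $(-\infty,0]$ in the strip. By lemmas \ref{zeros} and \ref{limit}, $B\chi_1L$ is a locally uniform limit of functions without zeros. It equals one at $p_0$, so it has no zeros by Hurwitz's theorem. Since $B\chi_1$ is holomorphic, $L$ has none either.
\end{proof}

\section{The structure constant}\label{constant}

It remains to compute $L$. In this section, plain symbols refer to $a=2-2g$, and symbols with a tilde refer to $a=g$. We tie the two spectral parameters together by
\be
\tilde s=-s,\qquad\text{so that}\qquad\tilde p=g-\tfrac12-s,\qquad\tilde h=h-s,
\ee
and we regard both $L$ and $\tilde L$ as functions of $s$. Their evenness in $p$ and in $\tilde p$ becomes
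\be\label{reflections}
L(s)=L(g-1-s),\qquad\tilde L(s)=\tilde L(2g-1-s).
\ee
The next lemma relates the two functions. Because the reflections in (\ref{reflections}) have different centers, it amounts to a difference equation with step $g$.

\begin{lem}\label{corner}
For $s\notin\mathbb R$, we have $L(s)=\Upsilon(s)\tilde L(s)$, where
\be\label{Upsilon}
\Upsilon(s):=\frac{\tilde\gamma_1}{\gamma_1}=16^s\,\frac{\Gamma(2g-2s)\,\Gamma(2+s-g)\,\Gamma(s+g)}{\Gamma(2+2s-g)\,\Gamma(2g-s)\,\Gamma(g-s)}.
\ee
\end{lem}

\begin{proof}
The translation $u\mapsto u+it$ exchanges $\vartheta_1$ with $\vartheta_4$ and $\vartheta_2$ with $\vartheta_3$. It also multiplies each by $e^{-i\pi u/2}$ and by a function of $t$. The exponents in (\ref{mdef}) sum to $2g$, so
\be
(\log m)_u(u+it,t)=(\log\tilde m)_u(u,t)-i\pi g.
\ee
By the chain rule, $\Psi^-(2+it-u,t)$ therefore solves the dual PDE with $\tilde m$ in place of $m$. This substitution exchanges $X$ and $Y$, and it turns $X^sq^{-h}$ into $X^{\tilde s}q^{-\tilde h}$. By the uniqueness in lemma \ref{floquet},
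\be\label{top}
\Psi^-(2+it-u,t)=\tilde\Psi^-(u,t).
\ee

For $t\leq1$, let $\psi_t(\zeta):=\Psi^-(1+t\zeta,t)$. This function is holomorphic in $0<\im\zeta<1$ and continuous on the closed strip. By quasi-periodicity, it grows at most exponentially. Cauchy's theorem gives
\be\label{cauchy}
\int_{\mathbb R}\psi_t(\zeta)e^{-\zeta^2}\dd\zeta=\int_{\mathbb R+i}\psi_t(\zeta)e^{-\zeta^2}\dd\zeta.
\ee

We now send $t\downarrow0$. By property \ref{it4} of lemma \ref{pairs} and lemma \ref{mass}, $\Psi^-$ is bounded on $[0,2]$ uniformly in $t\leq1$. So $|\psi_t(\zeta)|\leq Ce^{C|\zeta|}$ on $\mathbb R$, uniformly in $t$. For fixed real $\zeta$ and small $t$, the same property gives
\be
|\psi_t(\zeta)-\psi_t(0)|\leq C\int_{1-|\zeta|t}^1|\rho|(u,t)\,\dd u.
\ee
This tends to zero by (\ref{escape}), because $(1-U_t)/t\to\infty$. Since $\psi_t(0)=\gamma_1S^1(t)$, the left side of (\ref{cauchy}) tends to $\sqrt\pi\,\gamma_1L$. By (\ref{top}), the same argument with $a=g$ shows that the right side tends to $\sqrt\pi\,\tilde\gamma_1\tilde L$.
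\end{proof}

\begin{lem}\label{value}
For $p\notin\mathbb R$, we have $\chi_1L=16^hD$.
\end{lem}

\begin{proof}
Let $L_*:=16^hD/\chi_1$ and $\tilde L_*:=L_*/\Upsilon$. Both equal one at $s=0$, and $L_*$ is invariant under $s\mapsto g-1-s$. Here $1/\chi_1$ is a constant times $\Gamma(g+s)\Gamma(2g-1-s)$. We absorb these two factors and the six in (\ref{Upsilon}) into (\ref{Ddef}) by means of (\ref{Gshift}), and we find
\be\label{tildeL}
\tilde L_*(s)={\rm const}\times16^{\tilde h}\,\Xi(s)\,\Xi(2g-1-s),\qquad\Xi(s):=\frac{G(s+1)\,G(s+2-g)\,G(s+g)\,G(s+g+1)}{G(2s+2-g)}.
\ee
Thus $\tilde L_*$ is invariant under $s\mapsto2g-1-s$. By (\ref{reflections}) and lemma \ref{corner}, the ratio
\be
r(s):=L(s)/L_*(s)=\tilde L(s)/\tilde L_*(s)
\ee
is invariant under both reflections for $s\notin\mathbb R$, so it has period $g$.

The strip $|\re\tilde p|<1/2$ is $g-1<\re s<g$. All arguments of $G$ in (\ref{tildeL}) have positive real part there. Together with lemma \ref{nonzero}, this shows that $r$ is holomorphic and has no zeros in that strip, and that $r(0)=1$. The width of the strip exceeds $g$, so $r$ extends to a periodic entire function without zeros. By (\ref{Gshift}) and (\ref{Lbound}), $|r(s)|\leq Ce^{C|s|^3}$ on a closed substrip of width $g$, and therefore everywhere. Hence $r$ is the exponential of a polynomial. Periodicity forces the polynomial to have degree at most one, and reflection symmetry forces it to be constant. So $r=1$.
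\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Convergence of (\ref{block}) was noted after (\ref{identify}). By (\ref{identify}) and lemma \ref{value}, $\chi_1L\,F^0_h(t)=D\,\mathcal F_h(x)$. Also, $-\dd h/h=2p\,\dd p/(p_0^2-p^2)$. So (\ref{preintegral}) and (\ref{preseries}) are (\ref{integral}) and (\ref{series}).
\end{proof}

\begin{proof}[Proof of corollary \ref{tall}]
The denominators of $D$ are $G(1+g\pm2p)$, so $D$ is holomorphic in $|\re p|<1/2$. Since $x\sim16q$, lemmas \ref{limit} and \ref{value} give the first claim. We have $Z(3p_0)=0$ and $h(3p_0)=(\kappa-4)^2/2\kappa$. If $\kappa<6$, then $3p_0<1/2$ and $B(3p_0)>0$, and all arguments of $G$ in $D(3p_0)$ are positive.
\end{proof}

\section{Summary}

We have found the law of the number of CLE$_\kappa$ loops that cross a rectangle, for every $\kappa\in(4,8)$ and every aspect ratio (theorem \ref{main}). This includes the continuum distribution of the number of spanning clusters in critical percolation and the continuum crossing probability for the random cluster model with free sides. The generating function has only real zeros (theorem \ref{bernoulli}).

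For polygons with alternating sides, the corresponding problem reduces to choosing one element of the finite-dimensional space of \cite{fk}. Here only the tip of the exploration path supplies a null-state PDE. The finite basis is replaced by a one-parameter family of solutions with an inversion formula (lemmas \ref{pairs} and \ref{inversion}), and the coefficient is fixed by comparing the bottom and top sides of a very flat rectangle (lemmas \ref{corner} and \ref{value}). The method uses the fact that a rectangle has one modulus, which can serve as time. We have not treated free polygons with more than four marked vertices.

\appendix

\section{Identification with Virasoro conformal blocks}\label{cft}

In this appendix, we take $a=2-2g$ and prove (\ref{identify}). The argument is the standard decoupling of a level-two null vector \cite{bpz,bb}, which we write out as an identity of formal series.

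\begin{lem}\label{virasoro}
For $p\notin\mathbb R$, we have $16^hF^0=\mathcal F_h$ as formal series.
\end{lem}

\begin{proof}
Place the force point, the tip, and the two right corners at $x_1<x_2<x_3<x_4$. Let $\theta=(6-\kappa)/2\kappa$, and define
\be
\mathcal N:=\frac\kappa2\partial_2^2+\frac{2\partial_1}{x_1-x_2}-\frac{2\theta}{(x_1-x_2)^2}+\frac{2\partial_3}{x_3-x_2},\qquad\ell_k:=\sum_{l=1}^3x_l^{k+1}\partial_l+(k+1)\theta(x_1^k+x_2^k).
\ee
For a function $f$ of $w=(x_2-x_1)/(x_4-x_1)$ and $x=(x_3-x_1)/(x_4-x_1)$, the equation $\mathcal Af=0$ is equivalent to the null-state PDE
\be\label{nullstate}
\Big(\mathcal N+\frac{2\partial_4}{x_4-x_2}\Big)(x_2-x_1)^{-2\theta}f=0.
\ee
Direct computation gives $[\ell_k,\ell_n]=(n-k)\ell_{k+n}$ and, for $n\geq1$,
\be\label{commutator}
[\mathcal N,\ell_n]=2(n+1)x_2^n\,\mathcal N+2\sum_{k=2}^{n+1}(n+k)x_2^{k-2}\ell_{n-k}+\frac{c_\kappa}6(n^3-n)x_2^{n-2}.
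\ee

Let $\varphi$ solve (\ref{hyp}), and let $y=(x_2-x_1)/(x_3-x_1)$. We define a linear map $\Phi$ on the Verma module by
\be
\Phi(v_0)=(x_2-x_1)^{-2\theta}(x_3-x_1)^h\varphi(y),\qquad\Phi(L_{-k}v)=\ell_k\Phi(v)\quad\text{for $k\geq1$}.
\ee
The last relation then holds for $k=0$ and $k=-1$ too. Equation (\ref{hyp}) says that $\mathcal N\Phi(v_0)=0$. By (\ref{commutator}), the Virasoro relations, and induction on the level,
\be
\mathcal N\Phi(v)=2\sum_{k\geq2}x_2^{k-2}\,\Phi(L_kv).
\ee
Together with $L_kv_n=(h+n-k)v_{n-k}$, these identities show that the formal series $\sum_nx_4^{-h-n}\Phi(v_n)$ is translation invariant, is homogeneous of degree $-2\theta$, and solves (\ref{nullstate}). Setting $x_1=0$ and $x_4=1$, we obtain a formal solution $f=\sum_nx^{h+n}f_n(y)$ of $\mathcal Af=0$, with $f_0=\varphi$.

After conjugation by $(x_2-x_1)^{-2\theta}$, each $\ell_k$ is a first-order operator with polynomial coefficients that is tangent to $y=0$ and to $y=1$. So $f_n$ is obtained from $\varphi$ by applying a polynomial in $y$ and $y(1-y)\partial_y$. Hence $f_n$ is Neumann at $j$ whenever $\varphi$ is, and $f_n(j)$ is $\varphi(j)$ times a number that does not depend on $\varphi$. On $x_1=x_2=0$, the conjugated operator $\ell_k$ reduces to $x_3^{k+1}\partial_3$. This is the recursion $\langle v_n,L_{-k}v\rangle=(h+n-k)\langle v_{n-k},v\rangle$, so $f_n(0)=\varphi(0)\langle v_n,v_n\rangle$.

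We take for $\varphi$ the two normalized Neumann solutions of (\ref{hyp}) and pass to the coordinates $(u,q)$. We have $x=16q+O(q^2)$, and $y={\rm sn}^2(Ku)$ is an analytic function of $y_0=\sin^2(\pi u/2)$ and $q$, of the form $y_0+y_0(1-y_0)O(q)$. After division by $16^h$, the two formal solutions thus have property \ref{it1} of lemma \ref{pairs}. By property \ref{it3}, they are $\phi^0$ and $\phi^1$. The value of the first at $u=0$ is $16^{-h}\mathcal F_h(x)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{cardy92} J. Cardy, \emph{Critical percolation in finite geometries}, J. Phys. A \textbf{25} (1992), L201.
\bibitem{smirnov} S. Smirnov, \emph{Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits}, C. R. Acad. Sci. Paris S\'er. I \textbf{333} (2001), 239.
\bibitem{cardy01} J. Cardy, \emph{Conformal invariance and percolation}, arXiv:math-ph/0103018.
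\bibitem{hs} C. Hongler and S. Smirnov, \emph{Critical percolation: the expected number of clusters in a rectangle}, Probab. Theory Relat. Fields \textbf{151} (2011), 735.
\bibitem{watts} G. Watts, \emph{A crossing probability for critical percolation in two dimensions}, J. Phys. A \textbf{29} (1996), L363.
\bibitem{dubedat} J. Dub\'edat, \emph{Excursion decompositions for SLE and Watts' crossing formula}, Probab. Theory Relat. Fields \textbf{134} (2006), 453.
\bibitem{aizenman} M. Aizenman, \emph{On the number of incipient spanning clusters}, Nucl. Phys. B \textbf{485} (1997), 551.
\bibitem{cardy98} J. Cardy, \emph{The number of incipient spanning clusters in two-dimensional percolation}, J. Phys. A \textbf{31} (1998), L105.
\bibitem{sk} L. N. Shchur and S. S. Kosyakov, \emph{Probability of incipient spanning clusters in critical square bond percolation}, Int. J. Mod. Phys. C \textbf{8} (1997), 473.
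\bibitem{fk} S. M. Flores and P. Kleban, \emph{A solution space for a system of null-state partial differential equations}, parts I--IV, Commun. Math. Phys. \textbf{333} (2015). Part I is arXiv:1212.2301.
\bibitem{chw} M. Chen, C. Huang, and H. Wu, \emph{Classification of commutation relation for multi-chordal SLE}, arXiv:2610.04362.
\bibitem{fskz} S. M. Flores, J. J. H. Simmons, P. Kleban, and R. M. Ziff, \emph{A formula for crossing probabilities of critical systems inside polygons}, arXiv:1608.00170.
\bibitem{mw} J. Miller and W. Werner, \emph{Connection probabilities for conformal loop ensembles}, Commun. Math. Phys. \textbf{362} (2018), 415.
\bibitem{fpw} Y. Feng, E. Peltola, and H. Wu, \emph{Connection probabilities of multiple FK-Ising interfaces}, arXiv:2205.08800.
\bibitem{cai} G. Cai, \emph{Boundary four-point connectivities of conformal loop ensembles}, arXiv:2603.28161.
\bibitem{sheffield} S. Sheffield, \emph{Exploration trees and conformal loop ensembles}, Duke Math. J. \textbf{147} (2009), 79.
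\bibitem{cn} F. Camia and C. M. Newman, \emph{Two-dimensional critical percolation: the full scaling limit}, Commun. Math. Phys. \textbf{268} (2006), 1.
\bibitem{ks} A. Kemppainen and S. Smirnov, \emph{Conformal invariance of boundary touching loops of FK Ising model}, Commun. Math. Phys. \textbf{369} (2019), 49.
\bibitem{openai} OpenAI, \emph{Conformal limits of critical square-lattice random-cluster interfaces}, preprint (2026), github.com/openai/math.
\bibitem{bpz} A. A. Belavin, A. M. Polyakov, and A. B. Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nucl. Phys. B \textbf{241} (1984), 333.
\bibitem{barnes} E. W. Barnes, \emph{The theory of the double gamma function}, Phil. Trans. R. Soc. A \textbf{196} (1901), 265.
\bibitem{djs} J. Dubail, J. L. Jacobsen, and H. Saleur, \emph{Conformal two-boundary loop model on the annulus}, Nucl. Phys. B \textbf{813} (2009), 430.
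\bibitem{rs} S. Ribault and R. Santachiara, \emph{Liouville theory with a central charge less than one}, JHEP \textbf{08} (2015), 109.
\bibitem{djnrs} M. Downing, J. L. Jacobsen, R. Nivesvivat, S. Ribault, and H. Saleur, arXiv:2512.10400; M. Downing, J. L. Jacobsen, R. Nivesvivat, and H. Saleur, \emph{Two-point functions in boundary loop models}, arXiv:2602.12000.
\bibitem{jsw} S. Jin, X. Sun, and B. Wu, \emph{Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT}, arXiv:2611.27767.
\bibitem{zhan} D. Zhan, \emph{Stochastic Loewner evolution in doubly connected domains}, Probab. Theory Relat. Fields \textbf{129} (2004), 340.
\bibitem{flno} V. A. Fateev, A. V. Litvinov, A. Neveu, and E. Onofri, \emph{A differential equation for a four-point correlation function in Liouville field theory and elliptic conformal blocks}, J. Phys. A \textbf{42} (2009), 304011.
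\bibitem{al} F. Atai and E. Langmann, \emph{Series solutions of the non-stationary Heun equation}, SIGMA \textbf{14} (2018), 011.
\bibitem{siegmund} D. Siegmund, \emph{The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes}, Ann. Probab. \textbf{4} (1976), 914.
\bibitem{cjsw} G. Cai, S. Jin, X. Sun, and B. Wu, \emph{Correlation functions of 2D critical models via a KPZ relation for conformal blocks}, arXiv:2611.32485.
\bibitem{teschner} J. Teschner, \emph{On the Liouville three-point function}, Phys. Lett. B \textbf{363} (1995), 65.
\bibitem{ig1} J. Miller and S. Sheffield, \emph{Imaginary geometry I: interacting SLEs}, Probab. Theory Relat. Fields \textbf{164} (2016), 553.
\bibitem{ig3} J. Miller and S. Sheffield, \emph{Imaginary geometry III: reversibility of SLE$_\kappa$ for $\kappa\in(4,8)$}, Ann. Math. \textbf{184} (2016), 455.
\bibitem{km} S. Karlin and J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. \textbf{9} (1959), 1141.
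\bibitem{edrei} A. Edrei, \emph{On the generating function of a doubly infinite, totally positive sequence}, Trans. Amer. Math. Soc. \textbf{74} (1953), 367.
\bibitem{pazy} A. Pazy, \emph{Semigroups of Linear Operators and Applications to Partial Differential Equations}, Springer (1983).
\bibitem{bb} M. Bauer and D. Bernard, \emph{SLE martingales and the Virasoro algebra}, Phys. Lett. B \textbf{557} (2003), 309.
\end{thebibliography}

\end{document}
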